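\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\so}{\mathcal S_0}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\tv}{\tilde v}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\graph}{graph}

\begin{document}
\title[Prescribed scalar and higher order curvature]{Hypersurfaces of prescribed scalar and higher order curvature in Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
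In a globally hyperbolic Lorentzian manifold, barriers alone yield a closed hypersurface of prescribed scalar curvature; no convex function is needed. For every $3\le k\le n$ the equation $H_k=f(x,\nu)$ is solved between barriers if a strictly $k$-convex function exists, and an example shows that this assumption cannot be omitted. The curvature estimates hold in Riemannian manifolds as well.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $N$ be a smooth, connected, globally hyperbolic Lorentzian manifold of dimension $n+1$ with a compact Cauchy hypersurface $\so$. Let $F=H_k$, $2\le k\le n$, be the $k$-th elementary symmetric polynomial, defined on the cone $\Gamma_k=\{H_1>0,\dots,H_k>0\}\subset\R^n$. We study closed space-like hypersurfaces $M$ whose principal curvatures with respect to the past directed normal $\nu$ satisfy
\begin{equation}\label{eq}
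F_{|_M}=f(x,\nu)\qquad\forall\,x\in M.
\end{equation}
A symmetric tensor is called \emph{admissible} if its eigenvalues lie in $\Gamma_k$, and a space-like hypersurface is called admissible if its second fundamental form is.

The analogous problem for the mean curvature was solved in \cite{Ba,G1}, and for a class of functions containing $H_n$ in \cite{G2,G4}. Gerhardt \cite{G3} treated the scalar curvature operator $H_2$, building on estimates of Bayard \cite{Bay}; see also Enz \cite{En}. Apart from barriers, his theorem requires a strictly convex function on the region between them. We shall remove this requirement, and determine what happens for all other $k$.

Let $\Omega\subset N$ be open, connected and precompact, and let its boundary consist of two disjoint, achronal, connected, space-like hypersurfaces $M_1$, $M_2$ of class $C^{4,\alpha}$, with $M_1$ in the past of $M_2$. Let $f=f(x,\nu)$ be of class $C^{2,\alpha}$ for $x\in\bar\Omega$ and past directed time-like $\nu$, and suppose that for unit vectors $\nu$
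\begin{equation}\label{growth}
f\ge c_1>0,\qquad \nn{f_\beta}\le c_2(1+\nn\nu^k),\qquad \nn{f_{\nu^\beta}}\le c_3(1+\nn\nu^{k-1}),
\end{equation}
where $\nn\cdot$ is the norm of a Riemannian reference metric. For $k=2$ these are the conditions of \cite{G3}. They allow the quadratic dependence on $\nu$ that appears when the scalar curvature $R=-2H_2+\bar R+2\bar R_{\alpha\beta}\nu^\alpha\nu^\beta$ of $M$ is prescribed.

\begin{defn}
$M_2$ is an \emph{upper barrier} for $(F,f)$ if it is admissible and satisfies $F\ge f$. $M_1$ is a \emph{lower barrier} if $F\le f$ at all points, possibly none, at which it is admissible. A function $\chi\in C^2(\bar\Omega)$ is \emph{strictly $k$-convex} if the restriction of its Hessian to every space-like hyperplane is admissible.
\end{defn}

A strictly convex function is strictly $k$-convex for every $k$. Our main result is the following.

\begin{thm}\label{main}
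Let $F=H_k$, $2\le k\le n$, let $f$ satisfy \eqref{growth}, and let $M_1$, $M_2$ be a lower and an upper barrier for $(F,f)$. Assume that
\begin{itemize}
\item[(i)] $k=2$, or
\item[(ii)] there is a strictly $k$-convex function $\chi\in C^2(\bar\Omega)$.
\end{itemize}
Then \eqref{eq} has an admissible solution $M\subset\bar\Omega$ of class $C^{4,\alpha}$ which is a graph over $\so$.
\end{thm}

The distinction between $k=2$ and $k\ge3$ cannot be avoided.

\begin{thm}\label{counter}
For any $3\le k\le n$ there are $N$, $\Omega$ and a positive constant $f$ such that $M_1$, $M_2$ are smooth barriers for $(H_k,f)$, but no admissible graph of class $C^2$ in $\bar\Omega$ solves \eqref{eq}.
\end{thm}

Theorem \ref{main} rests on a curvature estimate which is valid in either signature. Let $N=I\times\so$, where $I$ is an open interval and $\so$ is closed and connected, carry a smooth metric
\begin{equation}\label{metric}
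d\bar s^2=e^{2\psi}\{\sigma\,(dx^0)^2+\sigma_{ij}(x^0,x)dx^idx^j\},\qquad\sigma=\pm1 .
\end{equation}
Denote by $\cU$ the bundle of pairs $(x,\nu)$ with $\langle\nu,\nu\rangle=\sigma$ and $\nu_0=\langle\nu,\partial_0\rangle>0$. These are the possible normals of space-like graphs; if $\sigma=-1$, they are the past directed unit vectors.

\begin{thm}\label{est}
Let $2\le k\le n$, let $\cK\subset\cU$ be compact, and let $c_0>0$. If $k\ge3$, assume that there is $\chi\in C^2(N)$ whose Hessian is admissible on $\nu^\perp$ for all $(x,\nu)\in\cK$. Then there is a constant $C$ with the following property. If $M=\graph u$, $u\in C^4(\so)$, is an admissible solution of \eqref{eq} with normals in $\cK$, and if at these normals $f\ge c_0^{-1}$ and $f$ and its first two derivatives are bounded by $c_0$, then the principal curvatures of $M$ are bounded by $C$.
\end{thm}

The constant is obtained by compactness and is not explicit. Choosing $N=\R^{n+1}\setminus\{0\}$, $x^0=\log|X|$ and $\chi=|X|^2$ we get

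\begin{cor}\label{euclid}
Let $2\le k\le n$, and let $M\subset\R^{n+1}$ be a closed, star-shaped, admissible $C^4$-hypersurface with $H_k=f(X,\nu)>0$, $|X|\le R$ and $\langle X,\nu\rangle\ge r>0$. Then its principal curvatures are bounded in terms of $n$, $k$, $r$, $R$, $\inf f$ and $\|f\|_{C^2}$.
\end{cor}

\begin{rem}
The corollary answers a question of Guan, Li and Li \cite[Remark 3.5]{GLL}. It was known for $k=n$, for $k=2$ and for convex solutions \cite{GRW,SX}, for semi-convex solutions \cite{GRW,Zh}, and for $k=n-1,n-2$ \cite{RW1,RW2}. Recently Yan \cite{Yan} proved it for $2k\ge n$, and independently Yang \cite{Yang} for $2k>n$. To our knowledge the range $3\le k<n/2$ was open.

For $k=2$ and flat ambient space, interior estimates in all dimensions are due to Li and Wu \cite{LW} for the Hessian equation and to Qiu and Yan \cite{QY} for the curvature equation. They rely on comparison with a second solution, which will not be used here.
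\end{rem}

The main new step is Proposition \ref{pinch}. At a maximum point of $\log H+\phi(x,\nu)$, where $\phi$ is \emph{any} fixed function, all but the $k-1$ largest principal curvatures are $o(H)$ as $H\to\infty$. This follows from a Liouville theorem for blow-up limits. Thus a small ``dynamic semi-convexity'' bound, which is a hypothesis in the higher dimensional result of Shankar and Yuan \cite{SY}, holds automatically at the only point where it is needed. Blow-up and a Liouville theorem were used by Dinew and Ko\l odziej \cite{DK} for a different purpose, the gradient estimate for complex Hessian equations.

The plan of the paper is this. Section \ref{S1} contains the algebraic inequalities, and Section \ref{S2} the geometric identities. The $C^1$-estimates are derived in Section \ref{S3}. Section \ref{S4} is devoted to the blow-up analysis. Theorem \ref{est} is proved in Section \ref{S5} when $\chi$ is available and in Section \ref{S6} for $k=2$. Theorems \ref{main} and \ref{counter} follow in Sections \ref{S7} and \ref{S8}.

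\section{Curvature functions}\label{S1}

We label the components of $\ka\in\R^n$ so that $\ka_1\ge\dots\ge\ka_n$. We write $(\ka|i)$ for $\ka$ with the $i$-th component deleted, $H=H_1$ and $|A|^2=\sum\ka_i^2$. By convention $H_0=1$, $\Gamma_0$ is the whole space, and $H_l=0$ if $l$ exceeds the number of variables. The partial derivatives of $F=H_k$ are $F_i=H_{k-1}(\ka|i)$ and $F_{ij}=H_{k-2}(\ka|ij)$ for $i\ne j$, while $F_{ii}=0$. Set
\begin{equation}\label{TE}
T=\sum_iF_i=(n-k+1)H_{k-1},\qquad E=\sum_iF_i\ka_i^2=HF-(k+1)H_{k+1}.
\end{equation}

The following facts are classical, cf.\ \cite{CNS}, \cite[Section 2]{HS}. The cone $\Gamma_k$ is convex, and $\ka\in\Gamma_k$ implies $(\ka|i)\in\Gamma_{k-1}$. The function $H_k^{1/k}$ is increasing and concave in $\Gamma_k$, also as a function of symmetric matrices, and vanishes on $\partial\Gamma_k$. The quotient $H_k/H_{k-1}$ is non-decreasing and concave in $\Gamma_{k-1}$. Moreover, by Lin and Trudinger \cite{LT},
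\begin{equation}\label{LT}
F_i\ge c^{-1}T\qquad\text{for }i\ge k,\ \ka\in\Gamma_k.
\end{equation}
In this section $c=c(n,k)$.

\begin{lem}
In $\Gamma_k$ we have $|A|\le H$ and
\begin{gather}
0<H_k/H_{k-1}\le n\ka_k,\qquad|\ka_i|\le n\ka_k\quad(i\ge k),\label{small}\\
T\ge\ka_k^{k-1},\qquad T\ge c^{-1}F^{(k-1)/k},\label{Tlow}\\
F_1\ka_1\ge c^{-1}F,\qquad E\ge F_1\ka_1^2\ge c^{-1}FH.\label{Elow}
\end{gather}
In particular, \eqref{LT} applies whenever $\ka_i\le0$.
\end{lem}

\begin{proof}
The first assertion follows from $H_1,H_2>0$. Letting $\ka_1,\dots,\ka_{k-1}$ tend to infinity shows $H_k/H_{k-1}\le\ka_k+\dots+\ka_n$. This gives \eqref{small}, also for $k=1$. Iterating $H_{k-1}\ge\ka_1H_{k-2}(\ka|1)$ we find $H_{k-1}\ge\ka_1\cdots\ka_{k-1}$, and \eqref{Tlow} follows from this and Maclaurin's inequality. Finally, $F/F_1=\ka_1+H_k(\ka|1)/H_{k-1}(\ka|1)$. The last quotient is either non-positive or, by \eqref{small}, at most $n\ka_1$.
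\end{proof}

\begin{lem}\label{bdry}
Let $\ka\in\bar\Gamma_k$ and $H_k(\ka)=0$. Then $\ka_k>0$ if and only if $H_{k+1}(\ka)<0$. In this case all $F_i$ and all $F_{ij}$, $i\ne j$, are positive.
\end{lem}

\begin{proof}
If $\ka_k=0$, then $H_{k+1}=0$ by \eqref{small}. Let $\ka_k>0$. If $F_i=0$, then $H_{k-1}(\ka|i)=H_k(\ka|i)=0$. When two consecutive coefficients of a polynomial with only real roots vanish, so do all lower ones. Hence $(\ka|i)$ has at most $k-2$ non-zero components, which is absurd. Thus $F_i>0$, so $(\ka|i)\in\Gamma_{k-1}$ and $F_{ij}>0$. By \eqref{TE}, $H_{k+1}<0$.
\end{proof}

By concavity, the quadratic form
\[
Q(\xi)=-\sum_{a,b}F_{ab}\xi_a\xi_b+\frac2F\Big(\sum_aF_a\xi_a\Big)^2
\]
is non-negative for $\ka\in\Gamma_k$. The next two lemmata will control the third order terms. Related inequalities, adapted to $\ka_1$ instead of $H$, are in \cite{Lu,Zh,DXZ,Yan}, and for $k=2$ in \cite{SY}. Our proof uses the recursion by which Huisken and Sinestrari \cite{HS} show the concavity of $H_k/H_{k-1}$.

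\begin{lem}\label{large}
Let $\ka\in\Gamma_k$, $i\le k-1$, and $\theta=\max(\frac k{k+1},\frac{k+1}{2k})<1$. Then
\[
F_i\Big(\sum_a\xi_a\Big)^2\le(\theta H+c\ka_k)\Big\{Q(\xi)+2\sum_{a\ne i}F_{ai}\xi_a^2\Big\}\qquad\forall\,\xi\in\R^n .
\]
\end{lem}

\begin{proof}
A prime denotes differentiation in the direction $\xi$, and all sums run over $a\ne i$. Put
\[
s=\frac F{F_i},\qquad r_a=\frac{F_i}{F_{ai}}=\ka_a+\frac{H_{k-1}(\ka|ia)}{H_{k-2}(\ka|ia)},\qquad S=\sum\ka_a,\qquad Z=\sum\frac{\ka_a^2}{r_a}.
\]
The $r_a$ are positive and concave. Since $i\le k-1$, the $(k-1)$-th largest component of $(\ka|ia)$, if there is one, is at most $\ka_k$. So \eqref{small} gives $r_a\le\ka_a+n\ka_k$. The second identity in \eqref{TE}, applied to $H_{k-1}(\ka|i)$, reads $Z=S-k(s-\ka_i)$, or
\begin{equation}\label{rec}
k(H-s)=Z+(k-1)S .
\end{equation}
In particular $0<s\le H$. Let $v_a=\xi_a-\ka_ar_a'/r_a$. Differentiating \eqref{rec} twice and using $r_a''\le0$ we obtain
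\begin{equation}\label{rec1}
H'=s'+\frac1k\sum\frac{\ka_av_a}{r_a}+\frac1k\sum\frac{\ka_a+(k-1)r_a}{r_a}\,\xi_a,\qquad -s''\ge\frac2k\sum\frac{v_a^2}{r_a}.
\end{equation}

Write $p=(\log F_i)'$. Since $F_i^{1/(k-1)}$ is concave, $-(\log F_i)''\ge p^2/(k-1)$. Hence
\[
\frac QF=-(\log F)''+|(\log F)'|^2\ge\frac{p^2}{k-1}+\Big(p+\frac{s'}s\Big)^2+\frac{s'^2}{s^2}-\frac{s''}s\ge\frac{k+1}k\frac{s'^2}{s^2}-\frac{s''}s .
\]
Therefore
\[
B:=\frac1{F_i}\Big\{Q+2\sum F_{ai}\xi_a^2\Big\}\ge\frac{k+1}k\frac{s'^2}s+\frac2k\sum\frac{v_a^2}{r_a}+2\sum\frac{\xi_a^2}{r_a}.
\]
By \eqref{rec1} and the Schwarz inequality, $H'^2\le DB$, where
\[
D=\frac{ks}{k+1}+\frac Z{2k}+\frac1{2k^2}\sum\frac{(\ka_a+(k-1)r_a)^2}{r_a}.
\]
The last sum is at most $Z+(k^2-1)S+c\ka_k$. Using \eqref{rec} again, we conclude
\[
D\le\frac k{k+1}\,s+\frac{k+1}{2k}(H-s)+c\ka_k\le\theta H+c\ka_k.\qedhere
\]
\end{proof}

\begin{lem}\label{elliptic}
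Let $\ka\in\Gamma_k$ and $F_i\ge\delta T$, $\delta>0$. Then, with $c_\delta=c(n,k,\delta)$,
\[
F_i\Big(\sum_a\xi_a-\frac1{F_i}\sum_aF_a\xi_a\Big)^2\le\big(H+c_\delta(1+\ka_k)\big)\sum_{a\ne i}\min(F_{ai},F_i)\,\xi_a^2 .
\]
\end{lem}

\begin{proof}
The bracket on the left equals $\sum_{a\ne i}d_a\xi_a$, where
\[
d_a=1-F_a/F_i=(\ka_a-\ka_i)F_{ai}/F_i,\qquad|d_a|\le\delta^{-1}.
\]
Now
\[
\sum_{a\ne i}\frac{F_i\,d_a^2}{\min(F_{ai},F_i)}\le\sum_ad_a(\ka_a-\ka_i)+\sum_ad_a^2=H-n\ka_i-\frac{kF}{F_i}+\frac{\ka_iT}{F_i}+\sum_ad_a^2 .
\]
From $\sum F_a\ka_a=kF$ and \eqref{small} we get $F_i|\ka_i|\le c\ka_kT$, so $|\ka_i|\le c_\delta\ka_k$. The Schwarz inequality finishes the proof.
\end{proof}

\section{Notations and preliminary results}\label{S2}

A globally hyperbolic manifold as in the introduction has the form \eqref{metric} with $\sigma=-1$ and $x^0$ increasing to the future. Its closed, connected, achronal, space-like hypersurfaces are graphs over $\so$, cf.\ \cite[Section 2]{G3}. In particular $M_i=\graph u_i$ with $u_1<u_2$, and $\bar\Omega=\{u_1\le x^0\le u_2\}$.

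In this section both signs of $\sigma$ are allowed. Greek indices refer to $N$ and Latin indices to $M$. Covariant derivatives are denoted by indices, preceded by a semicolon where necessary, and a comma marks partial derivatives. The formulas of Gau\ss, Weingarten and Codazzi are
\[
x_{ij}^\alpha=-\sigma h_{ij}\nu^\alpha,\qquad\nu_i^\alpha=h_i^lx_l^\alpha,\qquad h_{ij;l}-h_{il;j}=\bar R_{\alpha\beta\gamma\delta}\nu^\alpha x_i^\beta x_j^\gamma x_l^\delta .
\]
We introduce coordinates $q$ in the fibres of $\cU$ by $(\nu_\alpha)=\nu_0(1,-q)$. On $M=\graph u$ we have $q=Du$ and
\begin{equation}\label{graph}
h_{ij}=-\nu_0u_{,ij}+b_{ij},
\end{equation}
where $\nu_0$, $b_{ij}$ and the induced metric $g_{ij}$ are smooth functions of $(x,u,Du)$.

\begin{rem}\label{touch}
If $u\le\bar u$ with equality at some point, then $h_{ij}\ge\bar h_{ij}$ there. Hence, if $\graph\bar u$ is admissible at that point, so is $\graph u$, and its curvature $F$ is at least that of $\graph\bar u$.
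\end{rem}

In the rest of this section and in Sections \ref{S4}--\ref{S6}, a \emph{solution} is a hypersurface as in Theorem \ref{est}, with $\cK$ and $c_0$ fixed. The function $f$ may vary with the solution. The letter $c$ and the symbol $O$ refer to positive constants independent of the solution. By \eqref{Tlow} and \eqref{Elow},
\begin{equation}\label{basic}
H\ge c^{-1},\qquad T\ge c^{-1},\qquad F_iH\ge c^{-1},\qquad H\le cE .
\end{equation}
Pointwise computations are made in an orthonormal frame in which $h_{ij}$, and hence $F^{ij}=\partial F/\partial h_{ij}$, is diagonal.

The fibres of $\cU$ are hemispheres or hyperbolic spaces, with tangent spaces $\nu^\perp$. For a $C^2$-function $\phi$ on $\cU$ let $\dot\phi_i$, $\ddot\phi_{ij}$ be its gradient and Hessian along the fibre. Let $\phi_i$, $\phi_{ij}$ be the covariant derivatives of $\phi(x,\nu(x))$ on $M$. The chain rule and the Codazzi equations give
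\begin{equation}\label{chain}
\phi_i=\ka_i\dot\phi_i+O(1),\qquad\phi_{ii}=\ka_i^2\ddot\phi_{ii}+\sum_l\dot\phi_lh_{ii;l}+O(1+|\ka_i|),
\end{equation}
with constants depending on the $C^2$-norm of $\phi$. In particular
\begin{equation}\label{dF}
F_{;l}=\sum_iF_ih_{ii;l}=\ka_l\dot f_l+O(1).
\end{equation}
Define $\cL\varphi=F^{ij}\varphi_{ij}-\sum_l\dot f_l\varphi_l$. In $\cL\phi$ the terms $\ka_l\dot f_l\dot\phi_l$ cancel, and
\begin{equation}\label{Lphi}
\cL\phi=\sum_iF_i\ka_i^2\ddot\phi_{ii}+O(T+\sqrt{ET}).
\end{equation}

For $\rho\in C^2(N)$ the Gau\ss{} formula yields $\cL\rho=F^{ij}\rho_{\alpha\beta}x_i^\alpha x_j^\beta+O(1)$, so that $\cL\rho\ge-cT$. By concavity and homogeneity, $F^{ij}B_{ij}>0$ for every admissible $B_{ij}$. Admissibility is an open condition. Hence, on compact subsets of $\cU$ on which the Hessian of $\rho$ is admissible on $\nu^\perp$,
\begin{equation}\label{Lrho}
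\cL\rho\ge c^{-1}T-c .
\end{equation}

\begin{lem}\label{Psi}
Fix a Riemannian metric and a smooth $1$-form $Y$ on $\so$. If the constant $a$ is large, then $\Psi_Y=\exp(a|q-Y|^2)$ satisfies
\[
\cL\Psi_Y\ge c^{-1}E-cT .
\]
\end{lem}

\begin{proof}
A linear function $\ell$ of $\nu$ satisfies $\ddot\ell_{ij}=-\sigma\ell g_{ij}$, and the components of $q$ have the form $\ell/\nu_0$. Thus $\ddot q(X,X)=-2\,dq(X)\,\vartheta(X)$ along the fibre, where $\vartheta=d\log\nu_0$. With $\Phi=|q-Y|^2$ we get
\[
\frac{\ddot\Psi_Y(X,X)}{a\Psi_Y}=2|dq(X)|^2-2d\Phi(X)\vartheta(X)+a\,d\Phi(X)^2\ge2|dq(X)|^2-\frac{\vartheta(X)^2}a.
\]
For large $a$ this is positive definite on $\cK$. Now apply \eqref{Lphi}.
\end{proof}

The Ricci identities and the equations of Gau\ss{} and Codazzi imply the standard relation, cf.\ \cite[Lemma 9.1]{G3},
\begin{equation}\label{simons}
F^{rs}h_{ij;rs}=F_{;ij}-F^{ab,rs}h_{ab;i}h_{rs;j}+\sigma(kFh_i^lh_{lj}-Eh_{ij})+O(HT).
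\end{equation}
Here $F^{ab,rs}\eta_{ab}\eta_{rs}=\sum_{a\ne b}F_{ab}(\eta_{aa}\eta_{bb}-\eta_{ab}^2)$. We take the trace and apply \eqref{chain} to $f$. In view of \eqref{dF} and \eqref{basic} we arrive at

\begin{lem}
Let $\xi^i=(h_{11;i},\dots,h_{nn;i})$. Then
\begin{equation}\label{LH}
\cL H\ge\sum_iQ(\xi^i)+\sum_i\sum_{a\ne b}F_{ab}h_{ab;i}^2-cH(E+T).
\end{equation}
\end{lem}

\section{$C^1$-estimates}\label{S3}

In this section $N$ is Lorentzian. Let $(\eta_\alpha)=e^\psi(-1,0,\dots,0)$ and $\tv=\eta_\alpha\nu^\alpha\ge1$. A bound for $\tv$ confines the normals over $\bar\Omega$ to a compact subset of $\cU$. The following proof adapts \cite[Section 8]{G3} to arbitrary $k$.

\begin{prop}\label{C1}
Let $f$ satisfy \eqref{growth}, and let $M=\graph u\subset\bar\Omega$ be an admissible $C^3$-solution of \eqref{eq}. Then $\tv$ is bounded in terms of $\Omega$, $c_2$, $c_3$ and the maximum of $f$ on the unit normals of the slices $\{x^0=\mathrm{const}\}$.
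\end{prop}

\begin{proof}
Integrating \eqref{growth} along the fibres gives $f\le c\tv^k$. The orthonormal frame $(\nu,x_1,\dots,x_n)$ arises from a uniformly bounded frame by a boost. Both on vectors and on bivectors the eigenvalues of this boost are $1$ and $e^{\pm t}$, where $\cosh t=\tv$. So the frame vectors are $O(\tv)$, and the components of the ambient curvature tensor in this frame are $O(\tv^2)$.

Put $\eta_i=\eta_\alpha x_i^\alpha=-e^\psi u_i$, so that $\sum\eta_i^2=\tv^2-1$. Differentiating $\tv$ and $u$ we obtain
\begin{align}
\tv_i&=\ka_i\eta_i+O(\tv^2),\label{v1}\\
F^{ij}\tv_{ij}&\ge\tv E+\sum_l\eta_lF_{;l}-c\tv^2\sqrt{ET}-c\tv^3T-c\tv^{k+2},\label{v2}\\
|F^{ij}u_{ij}|&\le c\tv^2T+c\tv^{k+1}.\label{v3}
\end{align}

Let $b=\sup_\Omega x^0$ and $\lambda\ge1$. Consider a maximum point of $\log\tv+e^{\lambda(b-u)}$, and suppose that $\tv\ge2$ there. With $P=\lambda e^{\lambda(b-u)}\ge\lambda$ we have $\tv_i=P\tv u_i$, that is,
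\begin{equation}\label{v4}
\ka_i\eta_i=-Pe^{-\psi}\tv\eta_i+O(\tv^2).
\end{equation}
Choose $i$ with $\eta_i^2\ge(\tv^2-1)/n$. For large $\lambda$ it follows that $\ka_i\le-\tv$. By \eqref{LT}, \eqref{small} and \eqref{Tlow}, the quantities $T$ and $U=F^{ij}u_iu_j$ then satisfy
\[
\tv^{k-1}\le cT,\qquad c^{-1}\tv^2T\le U\le c\tv^2T .
\]
From \eqref{growth} and \eqref{v4} we also get $|\sum\eta_lF_{;l}|\le cP\tv^{k+2}$. The maximum principle, \eqref{v2} and \eqref{v3} now yield
\[
0\ge E-c\tv\sqrt{ET}-P^2U+\lambda PU-cP\tv^2T .
\]
Since $|\eta_i|\le\tv$, \eqref{v1} implies $P\sqrt U\le\sqrt E+c\tv\sqrt T$. Hence
\[
E-c\tv\sqrt{ET}\ge\big(P\sqrt U-c\tv\sqrt T\big)_+^2-c\tv^2T\ge P^2U-cP\tv^2T .
\]
Thus $\lambda U\le c\tv^2T$ with $c$ independent of $\lambda$, which is false for large $\lambda$. Therefore $\tv\le2$ at the maximum point, and the proposition follows.
\end{proof}

\section{Blow-up analysis}\label{S4}

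\begin{defn}
Let $\phi\in C^2(\cU)$. A \emph{blow-up sequence} for $\phi$ consists of solutions $M_m=\graph u_m$ and points $p_m\in M_m$, lying over $x_m\in\so$, with these properties: $H(p_m)\to\infty$; the pairs $(p_m,\nu(p_m))$ converge; and $p_m$ is a maximum point of $\log H+\phi$ over a ball of fixed radius about $x_m$.
\end{defn}

\begin{prop}\label{pinch}
Along every blow-up sequence $\ka_k(p_m)/H(p_m)\to0$.
\end{prop}

For the proof we may pass to subsequences. Constants in this section may depend on the sequence and on $\phi$, but not on $m$. The index $m$ is usually omitted. In a chart about $\lim x_m$ set
\[
\Lambda=H(p_m),\qquad w(y)=\Lambda\big(u(x_m)-u(x_m+y/\Lambda)\big).
\]
The domains of these functions exhaust $\R^n$. Indices on $w$ denote \emph{partial} derivatives with respect to $y$. The symbol $o(1)$ denotes quantities that tend to zero locally uniformly in $y$ as $m\to\infty$, all other parameters being fixed.

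Let $\hat h_{ij}=h_{ij}/\Lambda$, $\hat\ka=\ka/\Lambda$ and $\hat H=H/\Lambda$, where tensor components refer to the original chart. By \eqref{graph}, $\hat h_{ij}=\nu_0w_{ij}+b_{ij}/\Lambda$. The maximum property says $\hat H\le e^{\phi(p_m)-\phi}$. It first bounds $\hat H$, and hence $D^2w$. Then $\phi$ is uniformly Lipschitz in $y$, and we conclude
\begin{equation}\label{b1}
|Dw|+|D^2w|\le c,\qquad\hat H\le1+c|y|,\qquad H_k(\hat\ka)=o(1).
\end{equation}

Let $G^{ij}=F^{ij}/T$ and $\mathcal E=\sum_lG^{ij}w_{li}w_{lj}$. The matrix $(G^{ij})$ is positive and bounded, and $G^{ij}\hat h_{ij}=kf/(\Lambda T)$. Thus
\begin{equation}\label{b2}
G^{ij}w_{ij}=o(1).
\end{equation}
Differentiating \eqref{eq} with respect to $y^l$ gives
\[
G^{ij}\partial_l\hat h_{ij}-G^{ij}\hat h_j^r\,\partial_lg_{ir}=(\Lambda T)^{-1}\partial_lf=o(1).
\]
By \eqref{b2} the first term is $\nu_0G^{ij}w_{lij}+o(1)$. Up to $o(1)$, $\partial_lg_{ir}$ is a combination of $w_{l1},\dots,w_{ln}$ with bounded coefficients that do not depend on $l$. Hence
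\begin{equation}\label{b3}
G^{ij}w_{lij}=\beta^rw_{lr}+o(1),\qquad|\beta|\le c\sqrt{\mathcal E}.
\end{equation}

Finally, let $|\xi|\le2$. In a principal frame \eqref{LT} and the Schwarz inequality give
\[
T^{-1}\sum_iF_i\hat\ka_i^2\xi_i^2\ge c^{-1}\sum_{\ka_i<0}\hat\ka_i^2\xi_i^2\ge c^{-1}\min\Big(\sum_i\hat\ka_i\xi_i^2,0\Big)^2 .
\]
Therefore
\begin{equation}\label{b4}
G^{ij}w_{\xi i}w_{\xi j}\ge c^{-1}w_{\xi\xi}^2-o(1)\qquad\text{wherever }w_{\xi\xi}\le0 .
\end{equation}
This ellipticity in directions of negative curvature also underlies the interior gradient estimates of \cite{Ko,CW}.

We may assume that $w\to w_\infty$ in $C^1_{\rm loc}(\R^n)$. Let $K$ be the closed convex hull of $Dw_\infty(\R^n)$. It is compact; let $S(y)=\max_{q\in K}q\cdot y$ be its support function.

\begin{lem}\label{down}
$R^{-1}w_\infty(Ry)\to S(y)$ locally uniformly as $R\to\infty$.
\end{lem}

\begin{proof}
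These functions are uniformly Lipschitz and do not exceed $S$. If the lemma fails, there are therefore a unit vector $\xi$ and $\delta>0$ such that
\begin{equation}\label{fail}
w_\infty(R\xi)\le R(S(\xi)-2\delta)
\end{equation}
for arbitrarily large $R$. Given $y_0\in\R^n$ and such an $R$, write $y=y_0+R(s\xi+z)$ with $z\perp\xi$. On the cylinder $\mathcal D=\{|s|\le1,\,|z|\le1\}$ define
\[
\omega=R^{-1}(w(y)-w(y_0))-sS(\xi),\qquad\rho=s-B(\omega^2+|z|^2).
\]
If $R$ is large, depending on $y_0$, and $m$ is large, then $\omega\le-\delta+c|z|$ for $s=1$. We can thus fix $B$, independently of $y_0$ and $R$, so that
\[
\rho(y_0)=0,\qquad\rho\le1\text{ in }\mathcal D,\qquad\rho\le-1\text{ on }\partial\mathcal D .
\]
Put $X=R\,D\rho$. In view of \eqref{b2},
\begin{equation}\label{rho}
\begin{gathered}
|\rho|+|\omega|+|X|\le c,\qquad R^2G^{ij}\partial_i\partial_j\rho\ge-c-o(1),\\
X\cdot\xi=1-2B\omega(w_\xi-S(\xi)).
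\end{gathered}
\end{equation}
Here and below $c$ is independent of $y_0$, $R$ and of the parameters $\tau,\lambda,\e$ which we now introduce.

Let $\Phi(q)=q\cdot\xi+\frac\tau2|q|^2$ and $\Phi^*=\sup\Phi(Dw_\infty)\ge S(\xi)$, and consider
\[
W=\Phi(Dw)+\e e^{\lambda\rho}.
\]
We shall choose first $\tau>0$ small, then $\lambda\ge1$ large, and then $\e>0$ small, with $\e e^\lambda\le\tau$. After that we pick $y_0$ with $\Phi(Dw_\infty(y_0))>\Phi^*-\e/2$, then $R$ as above, and finally we let $m\to\infty$.

For large $m$ we have $W(y_0)>\Phi^*+\e/2$, whereas $W\le\Phi^*+\e/e+o(1)$ on $\partial\mathcal D$. So $W$ has an interior maximum. At that point $\Phi(Dw)\ge\Phi^*-\tau$, whence
\[
S(\xi)-c\tau\le w_\xi\le S(\xi)+o(1).
\]
By \eqref{rho}, for small $\tau$ the vector $\zeta=\xi+\tau Dw$ satisfies $|\zeta|\le2$ and $X\cdot\zeta\ge\frac12$. The equation $DW=0$ reads
\[
w_{\zeta i}=-tX_i,\qquad t=\e\lambda e^{\lambda\rho}/R ,
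\]
and $t$ has a positive lower bound independent of $m$. Hence $w_{\zeta\zeta}\le-t/2$, and \eqref{b4} shows $G^{ij}X_iX_j\ge c^{-1}$ for large $m$. Using \eqref{b3} and \eqref{rho} we obtain
\begin{align*}
0\ge G^{ij}\partial_i\partial_jW&\ge\tau\mathcal E-ct\sqrt{\mathcal E}+\frac tR\Big(\frac\lambda c-c\Big)-o(1)\\
&\ge\frac tR\Big(\frac\lambda c-c-\frac{c\,\e\lambda e^\lambda}\tau\Big)-o(1).
\end{align*}
For large $\lambda$ and small $\e$ the bracket is positive, and we have a contradiction.
\end{proof}

The next lemma is the Liouville theorem mentioned in the introduction. It says that, up to a linear function, $w_\infty$ depends on at most $k-1$ variables.

\begin{lem}\label{liouville}
$\dim K\le k-1$.
\end{lem}

\begin{proof}
Otherwise $S(y)\ge q_0\cdot y+b|\pi y|$ for some $q_0\in K$, some $b>0$ and an orthogonal projection $\pi$ of rank $k$. With respect to any metric, the quadratic form $|\pi y|^2$ has $k$ positive and $n-k$ vanishing eigenvalues. Since the $g_{ij}$ vary in a compact set of metrics, there is $\delta>0$ such that the eigenvalues of $\pi-2\delta I$ with respect to $g_{ij}$ stay in a compact subset of $\Gamma_k$.

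The polynomial $P(y)=q_0\cdot y+\frac b2(|\pi y|^2-\delta|y|^2)$ satisfies $P(0)=S(0)$, and $P<S$ on the unit sphere. By Lemma \ref{down} we can fix $R$ such that, for large $m$, the function $R^{-1}w(Ry)-P(y)$ has an interior minimum in the unit ball. At the corresponding point $D^2w\ge bR^{-1}(\pi-\delta I)$, and so $\hat h\ge\nu_0bR^{-1}(\pi-2\delta I)$ for large $m$. Hence $H_k(\hat\ka)\ge c^{-1}R^{-k}$, contrary to \eqref{b1}.
\end{proof}

It remains to transfer this information to the second derivatives at the single point $y=0$. This is possible because, by \eqref{b1}, $\hat H$ is almost maximal there.

\begin{proof}[Proof of Proposition \ref{pinch}]
Suppose that $\hat\ka(0)$ converges to a vector with positive $k$-th component. By Lemma \ref{bdry} the bounded function $\Theta=-H_{k+1}(\hat\ka)$ satisfies $\Theta(0)\ge3\delta$ for some $\delta>0$ and all large $m$. Fix $q_0\in K$, and let $\pi$ be the orthogonal projection onto $(K-q_0)^\perp$. Its rank is at least $n-k+1$ by Lemma \ref{liouville}. Since $\pi(Dw-q_0)=o(1)$, the function $Z=|\pi(Dw-q_0)|^2$ satisfies $Z+|DZ|=o(1)$.

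Let $L=(\Lambda^2T)^{-1}F^{ij}\nabla_i\nabla_j$ and $J=\Lambda^{-2}|\nabla h|$. In the coordinates $y$, $L$ is the sum of $G^{ij}\partial_i\partial_j$ and a first order operator with bounded coefficients. We claim that for large $m$, at all points with $|y|\le1$ and $\Theta\ge\delta$,
\begin{equation}\label{three}
L\hat H\ge c^{-1}J^2-c,\qquad L\Theta\ge-c(1+J^2),\qquad LZ\ge c^{-1}.
\end{equation}

At these points $\hat\ka$ has distance $o(1)$ from a compact subset of $\{\ka\in\bar\Gamma_k:H_k=0,\ H_{k+1}<0\}$. By Lemma \ref{bdry}, the numbers $\hat\ka_k$, $F_a(\hat\ka)$ and $F_{ab}(\hat\ka)$, $a\ne b$, lie between $c^{-1}$ and $c$. For $a\ne i$ the Codazzi equations give $h_{aa;i}=h_{ai;a}+O(1)$, and $h_{ii;i}$ is then determined by \eqref{dF}. Thus
\[
|\nabla h|^2\le c\sum_i\sum_{a\ne b}h_{ab;i}^2+c ,
\]
and the first inequality in \eqref{three} follows from \eqref{LH}. The second follows from \eqref{simons}, since $\Theta$ is a polynomial in $\hat h_i^j$ and $|F_{;ij}|\le c(|\nabla h|+H^2)$. For the third, \eqref{b3} yields
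\[
LZ=2G^{ij}\,\pi Dw_i\cdot\pi Dw_j+o(1),
\]
and here $(G^{ij})\ge c^{-1}I$. The range of $\pi$ meets the span of the first $k$ principal directions in a unit vector $\xi$, and $w_{\xi\xi}\ge c^{-1}$. This proves \eqref{three}.

Now consider in the closed unit ball
\[
W=\Theta+\lambda(\hat H-1)-\mu|y|^2+\gamma Z .
\]
Choose $\lambda$ so large that the coefficient of $J^2$ in the bound for $LW$ given by \eqref{three} is positive. By \eqref{b1} we can next choose $\mu>2\sup|\Theta|$ so large that
\[
\lambda(\hat H-1)-\mu|y|^2\le\delta-\tfrac\mu2|y|^2 .
\]
Since $W(0)\ge3\delta$, at a maximum point of $W$ we have $\Theta\ge2\delta+\frac\mu2|y|^2-\gamma Z$. For fixed $\gamma$ and large $m$ this point is therefore interior, and $\Theta\ge\delta$ there. Hence
\[
0\ge LW\ge c^{-1}\gamma-c(1+\lambda+\mu),
\]
which is false if $\gamma$ is large.
\end{proof}

\section{$C^2$-estimates}\label{S5}

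\begin{prop}\label{key}
There are positive constants $\e_0$ and $c_*$, independent of $\phi$, such that every blow-up sequence for $\phi$ has a subsequence along which
\begin{equation}\label{keyineq}
0\ge\cL\phi+\e_0\sum_iF_i\phi_i^2-c_*(E+T)\qquad\text{at }p_m .
\end{equation}
\end{prop}

\begin{proof}
In this proof $c$ is independent of $\phi$ and of the sequence. At $p_m$ we have $H_{;i}=-H\phi_i$ and
\[
0\ge H^{-1}\cL H-\sum_iF_i\phi_i^2+\cL\phi .
\]
In the second sum of \eqref{LH} we keep only the terms with $i\in\{a,b\}$. After relabelling,
\[
\cL H\ge\sum_iB_i-cH(E+T),\qquad B_i=Q(\xi^i)+2\sum_{a\ne i}F_{ai}h_{ai;a}^2\ge0 .
\]
So it suffices to show, for each $i$ and large $m$, that
\begin{equation}\label{Bi}
B_i\ge(1+\e_0)H^{-1}F_iH_{;i}^2-cH(E+T).
\end{equation}
Write $\xi=\xi^i$. Then $H_{;i}=\sum\xi_a$ and $h_{ai;a}=\xi_a+O(1)$. We may assume that $F_i/T$ converges. By Proposition \ref{pinch}, $\ka_k=o(H)$.

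\emph{Case 1: $\lim F_i/T>0$.} For large $m$, Lemma \ref{elliptic} gives
\begin{align*}
B_i&\ge\frac32\sum_{a\ne i}\min(F_{ai},F_i)\xi_a^2-cT\ge\frac43\frac{F_i}H\Big(H_{;i}-\frac{F_{;i}}{F_i}\Big)^2-cT\\
&\ge\frac54\frac{F_iH_{;i}^2}H-c\,\frac{F_{;i}^2}{F_iH}-cT .
\end{align*}
By \eqref{dF} and \eqref{basic}, $F_{;i}^2/(F_iH)\le cH^2\le cHE$, and \eqref{Bi} follows.

\emph{Case 2: $\lim F_i/T=0$.} By \eqref{LT} we have $i\le k-1$, and hence $\ka_i>0$. For those $m$ with $\ka_i\le1$, $\phi_i$ is bounded by \eqref{chain}. Then $H^{-1}F_iH_{;i}^2=HF_i\phi_i^2\le HT$ for large $m$, and \eqref{Bi} follows from $B_i\ge0$.

If $\ka_i>1$, we use $\ka_iH_{k-2}(\ka|i)=H_{k-1}-F_i$ to see that
\[
\sum_{a\ne i}F_{ai}=(n-k+1)H_{k-2}(\ka|i)\le T .
\]
For $0<\e<1$, Lemma \ref{large} therefore gives
\[
B_i\ge(1-\e)\Big\{Q(\xi)+2\sum_{a\ne i}F_{ai}\xi_a^2\Big\}-\frac c\e T\ge\frac{1-\e}{\theta+o(1)}\,\frac{F_iH_{;i}^2}H-\frac c\e T .
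\]
With $\e=(1-\theta)/2$ this proves \eqref{Bi} for some $\e_0=\e_0(k)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est} when $\chi$ exists]
Let $\Psi$ be the function of Lemma \ref{Psi} for $Y=0$, and put $\phi=\lambda\Psi+\mu\chi$. By that lemma and \eqref{Lrho} we can choose first $\lambda$ and then $\mu$ so large that
\[
\cL\phi\ge(c_*+1)(E+T)-c\mu
\]
on all solutions. If $H$ were not uniformly bounded, the maximum points of $\log H+\phi$ on suitable solutions would form a blow-up sequence. By \eqref{keyineq}, $E(p_m)$ would be bounded along a subsequence, although $H\le cE$.
\end{proof}

\section{$C^2$-estimates for the scalar curvature operator}\label{S6}

Now let $k=2$. Then $T=(n-1)H$, so \eqref{LT} and \eqref{Elow} give
\begin{equation}\label{two}
F_1\ka_1^2\ge c^{-1}T,\qquad F_i\ge c^{-1}T\quad(i\ge2).
\end{equation}
Because of \eqref{two}, a substitute for $\chi$ has to be convex only near its critical points. This observation is a form of the doubling argument of Guan and Qiu \cite{GQ,Qiu}. The idea of combining doubling with twice differentiability of a limit is taken from Shankar and Yuan \cite{SY}; see also \cite{FS}.

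\begin{lem}\label{double}
Let $\rho\in C^\infty(N)$, let $\Psi=\Psi_Y$ be as in Lemma \ref{Psi}, and let $\cK'\subset\cK$ be compact. Suppose that at each $(x,\nu)\in\cK'$ at least one of the following holds:
\begin{itemize}
\item[(a)] the Hessian of $\rho$ is admissible on $\nu^\perp$;
\item[(b)] $\langle q-Y,\,D\rho+\rho_{,0}\,q\rangle\ne0$, where $D\rho$ is the differential along $\so$.
\end{itemize}
Then, for all large $\beta$, no blow-up sequence for $\phi=\beta^4\Psi+\beta^6\rho$ has its limit in $\cK'$.
\end{lem}

\begin{proof}
If $\nu$ moves in its fibre in the direction of the tangential gradient of $\rho$, then $\nu_\alpha$ has velocity $\rho_\alpha$ modulo $\nu_\alpha$. So $q$ has velocity $-\nu_0^{-1}(D\rho+\rho_{,0}q)$, and (b) says that $\sum_i\dot\Psi_i\rho_i\ne0$. Both conditions are open. Hence $\cK'$ is covered by the interiors of two compact sets on which (a) and (b), respectively, hold.

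Suppose there were such a sequence. For large $\beta$, \eqref{keyineq} and Lemma \ref{Psi} give
\begin{equation}\label{d1}
0\ge c^{-1}\beta^4E-c\beta^4T+\beta^6\cL\rho+\e_0\sum_iF_i\phi_i^2
\end{equation}
at $p_m$, with $c$ independent of $\beta$. If the limit is interior to the first set, this contradicts \eqref{Lrho} for large $\beta$, because $T\to\infty$.

Otherwise $|\sum\dot\Psi_i\rho_i|\ge c^{-1}$. Since $\cL\rho\ge-cT$, \eqref{d1} implies $E\le c\beta^2T$ and $\sum F_i\phi_i^2\le c\beta^6T$. By \eqref{two},
\[
|\phi_1|\le c\beta^3\ka_1,\qquad\text{and}\qquad|\ka_i|\le c\beta,\quad|\phi_i|\le c\beta^3\quad(i\ge2).
\]
On the other hand $\phi_i=\beta^4(\ka_i\dot\Psi_i+O(1))+\beta^6\rho_i$, and $\ka_1\to\infty$. We infer $|\dot\Psi_1|\le c/\beta$ for large $m$, and $|\rho_i|\le c/\beta$ for $i\ge2$. Thus $|\sum\dot\Psi_i\rho_i|\le c/\beta$, which is a contradiction for large $\beta$.
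\end{proof}

The function that is needed near the critical points comes from a theorem of Alexandrov type, cf.\ \cite{CT,SY} for Hessian equations.

\begin{lem}\label{alex}
Let $\graph u_m$ be solutions, and let $u_m\to u$ uniformly. Then there are $x_0\in\so$ and $\bar u\in C^\infty(\so)$ such that $\bar u(x_0)=u(x_0)$, $\bar u>u$ in a punctured neighbourhood of $x_0$, and $\graph\bar u$ is space-like and admissible at $x_0$.
\end{lem}

\begin{proof}
(i) On $M_m$ we have $\Delta u_m=-\sigma\nu^0H+O(1)$ with $\sigma\nu^0\ge c^{-1}$. Integration gives $\int_{M_m}H\le c$. We work in a chart with $w_m=-u_m$ and $w=-u$. Since $|A|\le H$, the $D^2w_m$ are bounded in $L^1$. Hence $w$ is Lipschitz with $Dw\in BV$, and we may assume that $|D^2w_m|\,dx$ converges weakly to a Radon measure $\mu$.

Functions of bounded variation are almost everywhere differentiable in the $L^1$-sense \cite[Section 6.1]{EG}. Combining this with Poincar\'e's inequality and the differentiation theorem for measures, we find a point $x_0=0$, a quadratic polynomial $P$ and a number $\mu_0$ such that $v=w-P$ satisfies $v(0)=0$ and
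\begin{equation}\label{L1}
\int_{B_r}|v|=o(r^{n+2}),\qquad|\mu-\mu_0\,dx|(B_r)=o(r^n)\qquad(r\to0).
\end{equation}
We shall show that $v=o(|x|^2)$. Let $v_m=w_m-P$.

(ii) Since $H>0$, \eqref{graph} gives the uniformly elliptic inequality $g^{ij}\partial_i\partial_jv_m\ge-c$. The local maximum principle \cite[Theorem 9.20]{GT} yields, in the limit $m\to\infty$,
\[
v(x)\le cs^{-n}\int_{B_s(x)}|v|+cs^2 .
\]
Taking $s=\e|x|$ with arbitrary $\e>0$, we get $v\le o(|x|^2)$.

(iii) Let $d(r)=\max_{\bar B_r}(-v)$. Suppose that $d(r)\ge\delta r^2$ for some $\delta>0$ and arbitrarily small $r$. Then there are arbitrarily small $r$ with
\begin{equation}\label{dbl}
d(r)\ge\delta r^2\qquad\text{and}\qquad d(3r)\le27d(r).
\end{equation}
Indeed, otherwise $d(r)/r^2$, once it is at least $\delta$, would at least triple with each tripling of $r$ up to a fixed radius. Starting from smaller and smaller $r$, this contradicts the boundedness of $v$.

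Fix $r$ as in \eqref{dbl} and $x_1\in\bar B_r$ with $v(x_1)=-d$, where $d=d(r)$. Put $a=60d/r^2\ge60\delta$. For $z\in\bar B_{r/10}(x_1)$ the function $v+\frac a2|x-z|^2$ is at least $3d$ on $\partial B_{3r}$ and at most $-\frac7{10}d$ at $x_1$. For large $m$ the minimum points of $v_m+\frac a2|x-z|^2$ in $\bar B_{3r}$ are therefore interior, and they lie in the compact set
\[
\Sigma=\{x\in\bar B_{3r}:v(x)\le-d/2\}.
\]
At these points $z=x+a^{-1}Dv_m$ and $D^2v_m\ge-aI$. So $\ka_n\ge-ca$, where $c$ may now depend on $\delta$ and $P$, but not on $r$ or $m$. From $c_0\ge H_2\ge\ka_1\ka_2-ca\ka_1$ and $\ka_1\ge c^{-1}$ we get $\ka_2\le ca$. Thus $I+a^{-1}D^2v_m$ is the sum of a bounded matrix and a matrix of rank one, and
\[
0\le\det(I+a^{-1}D^2v_m)\le c(1+|D^2w_m|).
\]
The area formula gives $r^n\le c\int_\Sigma(1+|D^2w_m|)$. Letting $m\to\infty$ and using \eqref{L1}, we obtain
\[
r^n\le c(|\Sigma|+\mu(\Sigma))\le c|\Sigma|+o(r^n)\le\frac cd\int_{B_{3r}}|v|+o(r^n)=o(r^n).
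\]
This contradiction proves $v=o(|x|^2)$.

(iv) For $\e>0$ the function $w_m-P-\e|x|^2$ now has a local maximum at points that tend to $0$. We apply Remark \ref{touch} at these points, and let first $m\to\infty$ and then $\e\to0$. It follows that at $0$ the graph of $-P$ has its normal in $\cK$ and its curvatures in $\bar\Gamma_2$, with $H_2\ge c_0^{-1}$. So it is admissible there. For small $\e$, any smooth $\bar u$ which equals $-P+\e|x|^2$ near $0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est} for $k=2$]
Suppose that $M_m=\graph u_m$ are solutions with $\max H\to\infty$. We may assume that $u_m\to u$ uniformly. Take $x_0$ and $\bar u$ from Lemma \ref{alex}, and set $\rho=x^0-\bar u$, $Y=D\bar u$.

Choose a small closed ball $B$ about $x_0$ such that the level sets of $\rho$ are admissible along $\graph u_{|_B}$, and $u-\bar u\le-4\delta$ on $\partial B$ for some $\delta>0$. Let $\cK'$ be the part of $\cK$ over $\graph u_{|_B}$. The expression in (b) is $|q-D\bar u|^2$. Where it vanishes, the Hessian of $\rho$ on $\nu^\perp$ is $\nu_0^{-1}$ times the second fundamental form of the level set, so (a) holds. Thus Lemma \ref{double} applies to $(\rho,Y,\cK')$.

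Let $B'\subset B$ be an open ball about $x_0$ in which $u-\bar u\ge-\delta$. There is $\tilde\rho\in C^\infty(\so)$ with $-3\delta\le\tilde\rho\le-2\delta$ and without critical points outside $B'$. To obtain it, rescale a Morse function and move its finitely many critical points into $B'$ by a diffeomorphism of the connected manifold $\so$. Let $\tilde Y=-tD\tilde\rho$, and let $\tilde\cK'$ be the part of $\cK$ over $\so\setminus B'$. For large $t$, condition (b) holds for $(\tilde\rho,\tilde Y)$ on $\tilde\cK'$.

Let $\phi$ and $\tilde\phi$ be the corresponding functions of Lemma \ref{double}, with the same large $\beta$. If $\beta$ and $m$ are large, then on $M_m$ we have $\phi<\tilde\phi$ over a fixed neighbourhood of $\partial B$, and $\phi>\tilde\phi$ over $B'$. Let $p_m\in M_m$ realize the larger of the two numbers
\[
\max_B(\log H+\phi),\qquad\max_{\so}(\log H+\tilde\phi).
\]
Then $H(p_m)\to\infty$. If the first number is the larger one infinitely often, the corresponding $p_m$ stay away from $\partial B$, and a subsequence is a blow-up sequence for $\phi$ with limit in $\cK'$. Otherwise the $p_m$ eventually lie over $\so\setminus B'$, and a subsequence is a blow-up sequence for $\tilde\phi$ with limit in $\tilde\cK'$. Both alternatives are excluded by Lemma \ref{double}.
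\end{proof}

\section{Existence of a solution}\label{S7}

We now prove Theorem \ref{main}. By Proposition \ref{C1} and Theorem \ref{est}, the admissible solutions in $\bar\Omega$ are uniformly space-like, and their curvatures stay in a compact subset of $\Gamma_k$. The equation $F^{1/k}=f^{1/k}$ is then uniformly elliptic and concave. The estimates of Evans and Krylov, cf.\ \cite[Section 17.4]{GT}, bound the solutions in $C^{2,\alpha'}$ for some $\alpha'>0$. Only two derivatives of $f$ enter these bounds.

It therefore suffices to treat smooth $f$ for which the barrier inequalities are strict. Indeed, as in \cite[Section 2]{G3} we can add to $f$ a small function of $x$ that is positive on $M_1$ and negative on $M_2$. We then approximate by smooth functions in the fine $C^2$-topology, which preserves \eqref{growth} with uniform constants. A subsequence of the corresponding solutions converges in $C^2$ to an admissible $C^{2,\alpha'}$-solution of the original problem, and this is of class $C^{4,\alpha}$ by Schauder theory.

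\begin{lem}\label{start}
There is a smooth positive function $f_0=f_0(x)$ on $\bar\Omega$ with the following properties. The $M_i$ are strict barriers for $(F,f_0)$; exactly one admissible graph in $\bar\Omega$ solves $F=f_0$; and the linearized operator at this solution is invertible.
\end{lem}

\begin{proof}
Choose a small $d>0$ and a smooth function $u_0$ that is $C^2$-close to $u_2-d/2$, and put $s=x^0-u_0$. We can arrange that $0<s<d$ on $M_2$, that $s<-3d$ on $M_1$, and that the level sets of $s$ are space-like and admissible for $|s|\le3d$.

Let $\vartheta$ be smooth and non-decreasing, with $\vartheta(s)=s$ for $|s|\le2d$ and $\vartheta'(s)=0$ for $|s|\ge3d$. Let $\zeta$ be smooth, with $\zeta=0$ for $|s|\le d$ and $\zeta=1$ for $|s|\ge2d$. For small $\e>0$ the function
\[
\tau=\vartheta(s)+\e\,\zeta(s)\,x^0
\]
has the same sign as $s$ in $\bar\Omega$. Its differential is time-like and lies in the same cone as $dx^0$: for $|s|\le2d$ it is close to $ds$, and elsewhere it equals $\vartheta'ds+\e\,dx^0$.

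Let $G(x)$ be the value of $H_k$ for the level set of $\tau$ through $x$. Choose a smooth positive $\tilde G\ge G$ on $\bar\Omega$ with $\tilde G=G$ where $s\ge-d/2$. Put $f_0=e^{-\lambda\tau}\tilde G$. For large $\lambda$ the $M_i$ are strict barriers, and $\graph u_0$ is a solution.

Let $M\subset\bar\Omega$ be any admissible solution. At a positive maximum of $\tau_{|_M}$, Remark \ref{touch} would give $F\ge G>f_0$. At a negative minimum it would give $G\ge F=f_0>\tilde G$. Hence $M=\graph u_0$.

The linearization of $F-f_0$ at $u_0$ has principal part $-\nu_0F^{ij}\partial_i\partial_j$. Its coefficient of order zero is $\partial_0(G-f_0)=\lambda G>0$. So it is invertible.
\end{proof}

The functions $f_t=tf+(1-t)f_0$, $0\le t\le1$, satisfy \eqref{growth} uniformly, and the $M_i$ are strict barriers for each of them. Let $\mathcal Z$ be the set of all $u\in C^{4,\alpha}(\so)$ with $u_1\le u\le u_2$ whose graph is admissible and solves $F=f_t$ for some $t$. By the a priori estimates and Schauder theory, $\mathcal Z$ is compact. By Remark \ref{touch}, its elements satisfy $u_1<u<u_2$; note that $M_1$ would be admissible at a point of contact.

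Let $\mathcal O$ be a small bounded neighbourhood of $\mathcal Z$ in $C^{4,\alpha}(\so)$. Then the functions in $\bar{\mathcal O}$ lie between the barriers, the operators $F-f_t$ are uniformly elliptic on $\bar{\mathcal O}$, and they have no zeros on $\partial\mathcal O$. For such operators Li \cite{Li} has defined an integer degree. It is invariant under homotopy, vanishes if there is no zero, and equals $\pm1$ if there is exactly one zero and the linearization at it is invertible. By Lemma \ref{start} the degree is $\pm1$ for $t=0$, and hence for $t=1$. This proves Theorem \ref{main}.\qed

\section{A counterexample}\label{S8}

We finally prove Theorem \ref{counter}. The construction places a singularity of the kind found by Pogorelov \cite{Po} and Urbas \cite{Ur} along a closed, totally geodesic submanifold.

Let $3\le k\le n$, and let $\so=\mathbb T^{k-1}\times\mathbb T^{n-k+1}$ be a product of flat tori with coordinates $(x,y)$. Choose smooth functions as follows:
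\begin{itemize}
\item $\varrho=\varrho(x)$ equals $|x|^2$ in a ball $B$ about $0$, and is positive for $x\ne0$;
\item $a=a(t)>0$ equals $e^{-t}$ for $t\ge-1$, and is constant for $t\le-2$;
\item $\gamma=\gamma(t)$ vanishes for $t\le0$, and $\gamma'(t)=e^{-1/t}$ for $t>0$.
\end{itemize}
We equip $N=\R\times\so$ with the metric
\[
-dt^2+a^2|dx|^2+e^{2\varphi}|dy|^2,\qquad\varphi=a(t)\varrho(x)-\gamma(t).
\]
It is globally hyperbolic, since $\so$ is compact. The slice $M_1=\{t=-2\}$ is totally geodesic. So it is nowhere admissible and is a lower barrier for every $f$.

For $0<s\le\frac12$ put
\[
R=s^2+\varrho(x),\qquad u_s=|\log s|^{-1}+\e\big((2s^2)^{2/3}-R^{2/3}\big).
\]

\begin{lem}
If $\e>0$ is small, the graphs of the $u_s$ are space-like and strictly convex, and they satisfy $H_k\ge\delta$ with $\delta>0$ independent of $s$.
\end{lem}

\begin{proof}
Since $|D\varrho|^2\le c\varrho$, we have $|Du_s|\le c\e$. For small $\e$ also $-1\le u_s\le2$, and the graphs are uniformly space-like, with $\nu=-\nu_0(\partial_t+a^{-2}Du_s)$ and $1\le\nu_0\le2$.

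The second fundamental form splits into two blocks. In the $x$-directions it is
\[
\nu_0\big(\e D^2R^{2/3}+a^2I-2Du_s\otimes Du_s\big).
\]
In $B$ we have $D^2R^{2/3}\ge\frac49R^{-1/3}I$. Outside $B$ this matrix is bounded and $R$ is bounded from below. We fix $\e$ small and let $c$ depend on it. Then the $k-1$ corresponding principal curvatures are everywhere at least $c^{-1}R^{-1/3}$.

The other $n-k+1$ principal curvatures are equal to
\[
\varphi_\alpha\nu^\alpha=\nu_0\Big(a\varrho+\gamma'(u_s)+\tfrac23\e\,a^{-1}R^{-1/3}|D\varrho|^2\Big),
\]
and this is at least $c^{-1}R^{2/3}$. Outside $B$ the first term suffices. In $B\cap\{\varrho\ge s^2\}$ the third term does. Where $\varrho\le s^2$ we have $u_s\ge|\log s|^{-1}$, and so $\gamma'(u_s)\ge s\ge c^{-1}R^{2/3}$.

Altogether $H_k\ge c^{-1}R^{(3-k)/3}$. This has a positive lower bound, because $k\ge3$ and $R$ is bounded.
\end{proof}

Let $M_2=\graph u_{1/2}$, and let $f$ be any constant with $0<f<\delta$. Then $M_2$ is an upper barrier. Suppose that $\graph u\subset\bar\Omega$ is an admissible $C^2$-solution of $H_k=f$. By Remark \ref{touch}, $u\le u_s$ implies $u<u_s$. The set of $s\in(0,\frac12]$ with $u\le u_s$ is thus open and closed, and it contains $\frac12$. Letting $s\to0$ we find $u(0,y)\le0$ for all $y$.

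Now $d\varphi=0$ on $\{x=0,\ t\le0\}$, so the Christoffel symbols with two lower $y$-indices vanish there. At a minimum point of $u(0,\cdot)$ the $y$-directions are tangent to $\graph u$, and on them the second fundamental form equals $-\nu_0D_y^2u\le0$. They span a space of dimension $n-k+1$, whence $\ka_k\le0$. This contradicts \eqref{small}, and Theorem \ref{counter} is proved.\qed

\end{document}
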